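\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem*{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem*{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Av}[1]{\Big\langle #1\Big\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}

\title[Existence of the neutron drip line]{Existence of the neutron drip line\\ in many-body Schr\"odinger theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a given number of protons can bind only finitely many neutrons. The result holds for the many-body Schr\"odinger operator with general short-range forces that leave neutron matter unbound. If the forces saturate, then there are only finitely many nuclei altogether.
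\end{abstract}

\maketitle

We study the Hamiltonian
$$
H=\sum_{j=1}^A(-\Delta_j)+\sum_{I}w_I+\alpha\sum_{i<j}\frac{q_iq_j}{|x_i-x_j|}=:T+W+\alpha V ,\qquad \alpha>0,
$$
of a nucleus with $Z$ protons and $N=A-Z$ neutrons. Nucleon $j$ has a position $x_j\in\R^3$, spin $1/2$ and a charge $q_j\in\{0,1\}$. Wave functions are antisymmetric in the nucleons, and $\sum q_j=Z$. We remove the center of mass, so a \emph{state} is a translation invariant function which is in $H^1$ modulo translations. A hard core is allowed, but not required: for a fixed $d_0\ge0$, states vanish whenever $|x_i-x_j|<d_0$ for some $i\ne j$. We write $E(Z,N)$ for the infimum of the energy over normalized states, and we call a minimizer a ground state.

The sum $W$ runs over the sets $I\subset\{1,\dots,A\}$ with $2\le|I|\le m$, and there is one fixed $k$-body potential for each $k\le m$. Thus $w_I$ is a measurable function of $(x_i)_{i\in I}$ with values in the Hermitian matrices acting on the spins and charges in $I$. It is invariant under permutations, under translations and under simultaneous rotations of positions and spins, and it commutes with $\sum_{i\in I}q_i$. This includes tensor, charge exchange and three-body forces. With $d_I$ the diameter of $\{x_i\}_{i\in I}$, we assume that
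\begin{equation}\label{eq:decay}
\|w_I\|\le C_0e^{-\mu d_I}
\end{equation}
for some $\mu>0$. We also assume that there are $\kappa\in(0,1)$ and $a_Z\in[0,\infty)$, with $a_0=0$, such that for all $Z$ and $N$
\begin{equation}\label{eq:stab}
T+W\ge\kappa\,(T+U)-a_Z,\qquad U:=\sum_I(1+d_I)^3\|w_I\| .
\end{equation}
For $Z=0$ this says that neutrons alone do not bind, even if their mass and their interaction are changed slightly. For two-body forces the case $Z=0$ implies all others, with a smaller $\kappa$, by the Lieb--Thirring inequality. We say that the forces \emph{saturate} if one can take $a_Z\le aZ$. For example, by \eqref{eq:LY} below, all of this holds if $d_0>0$ and the forces among neutrons are weak enough, no matter how strong the forces involving protons are.

It is a basic expectation in nuclear physics that the chart of nuclei is bounded in two directions. Nuclei with too many protons undergo fission, and the isotopes of each element end at the \emph{neutron drip line}; see \cite{SHSS} for computations of this line from two- and three-body forces. The first limit is well understood in the liquid drop model. There, nonexistence of large nuclei is due to Kn\"upfer--Muratov \cite{KM} and Lu--Otto \cite{LO}. Frank--Killip--Nam \cite{FKN} found a short quantitative proof, and Chodosh--Gianocca \cite{CG} recently obtained the sharp threshold. That model, however, prescribes the density and the proportion of protons, so it says nothing about the second limit.

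For electrons in an atom, the analogue of the drip line is the theorem of Ruskai \cite{Ru} and Sigal \cite{Si}; see \cite{Li,OA} for bounds on the number of electrons. These results rest on the long-range repulsion felt by an outer electron. A neutron feels no such repulsion. Even for an ideal Fermi gas attracted by one mobile particle, the recoil of that particle couples the fermions, and one-body eigenvalue bounds do not settle the question. For the zero-range version of this system, Moser and Seiringer proved a lower bound on the energy that is uniform in $N$ \cite{MS1}, and they state in \cite{MS2} the expectation that only finitely many fermions bind. We prove the following.

\begin{theorem}
Assume \eqref{eq:decay} and \eqref{eq:stab}. For every $Z$ there is $N_c(Z)<\infty$ such that $H$ has no ground state if $N>N_c(Z)$.
\end{theorem}

\begin{corollary}
If, in addition, the forces saturate, then $H$ has a ground state for only finitely many pairs $(Z,N)$.
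\end{corollary}

We know of no earlier proof that the drip line exists. The theorem also excludes ground states at the threshold of the continuum, and it makes no assumption about zero energy resonances of the nuclei. The case $Z=1$ contains the ideal Fermi gas with a mobile impurity of equal mass and any radial potential satisfying \eqref{eq:decay}. We do not treat zero-range or momentum dependent forces, and the proof gives no explicit value of $N_c(Z)$.

The Pauli principle limits the number of neutrons in each dyadic shell around the protons (Lemma~\ref{lem:ext}). The difficulty is to rule out arbitrarily long sequences of nested halos. We do this by proving a many-body Hardy inequality by induction on the length scale. It rests on three facts. Outer neutrons with nonzero angular momentum can be removed with a gain in energy. So can the outermost $s$-wave neutron with spin up, because $s$-wave fermions of equal spin cannot pass each other. Finally, removing $s$-wave neutrons with spin down does not change $N/2+J$, where $J$ is the third component of the total angular momentum.

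The ordering of one-dimensional fermions is an idea of Lieb and Mattis \cite{LM}. Exterior estimates iterated over scales appear in the work on ionization \cite{So,FNV}, and localization into states with fewer particles is developed in \cite{Le}. The corollary follows by combining the theorem with the averaging over planes from \cite{FKN}.

\bigskip

We begin with notation and some standard tools. If $Z=0$ and $N\ge2$, then $H\ge\kappa T$ and $E(0,N)=0$, so there is no ground state. From now on $Z\ge1$. We write $\av{B}_\psi=\langle\psi,B\psi\rangle$, also when $\psi$ is not normalized, and integrals include sums over spins and charges. Placing two clusters far apart gives
\begin{equation}\label{eq:sub}
E(Z,N)\le E(Z',N')+E(Z-Z',N-N').
\end{equation}
In particular, $E(Z,N)$ is nonpositive and nonincreasing in $N$.

Let $\delta_j$ be the distance from $x_j$ to the nearest other nucleon, and $r_j$ its distance to the set of protons. For a neutron, $\delta_j\le r_j$. By \cite[Theorem~5]{LY}, there is a universal $c>0$ such that, for any number of fermions with at most four internal states,
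\begin{equation}\label{eq:LY}
T\ge c\sum_j\delta_j^{-2}.
\end{equation}
We put $u_j=\sum_{I\ni j}(1+d_I)\|w_I\|$ and
$$
G_\psi(r)=\sum_j\int\one(r_j\ge r)\Big(|\nabla_j\psi|^2+(\delta_j^{-2}+u_j)|\psi|^2\Big).
$$
For normalized $\psi$ and all $\theta,r>0$ we have
\begin{equation}\label{eq:excl}
\Av{\sum_{r_j\ge r}r_j^{-2}}_\psi\le\theta\,G_\psi(r/2)+C_\theta Zr^{-2}.
\end{equation}
Indeed, fix the protons and cover the points at distance between $R$ and $2R$ from them by $C_\tau Z$ disjoint cubes of side $\tau R$, with $\tau$ small. As in \cite{DL}, the kinetic energy of $n$ neutrons in such a cube is at least $\pi^2(\tau R)^{-2}(n-2)$. Summing over the cubes and over $R=r,2r,4r,\dots$ gives \eqref{eq:excl}.

Our partitions of unity are built from \emph{angles}. These are Lipschitz functions $\beta_a$ of the positions and charges with values in $[0,\pi/2]$, of which locally only finitely many are nonzero. For a finite set $S$ of indices let $F_S=\prod_{a\in S}\sin\beta_a\prod_{a\notin S}\cos\beta_a$. Then $\sum_SF_S^2=1$, and we have the IMS inequality
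\begin{equation}\label{eq:IMS}
\sum_S\av{H}_{F_S\psi}\le\av{H}_\psi+\sum_a\Av{|\nabla\beta_a|^2+C\sum_I\|w_I\|(\osc_I\beta_a)^2}_\psi .
\end{equation}
Here $\osc_I\beta$ is the largest change of $\beta$ under a permutation of the charges within $I$. The last term arises because a matrix element of $w_I$ between charge configurations $q$ and $q'$ is multiplied by $\prod_a\cos(\beta_a(q)-\beta_a(q'))$.

Throughout, $\Theta$ is the function that equals $0$ on $(-\infty,1]$, equals $\pi/2$ on $[2,\infty)$ and is linear in between. When a cutoff is applied to a translation invariant function, positions are measured from the center of mass. This does not increase the gradient of the cutoff.

\begin{lemma}\label{lem:split}
Let $\beta:\R^3\to[0,\pi/2]$ be Lipschitz and $\beta_j=\beta(x_j)$. Call $I$ \emph{cut} unless the $\beta_j$, $j\in I$, are all equal to $0$ or all equal to $\pi/2$. For a state $\psi$ let
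$$
\cE=\Av{H-E(Z,N)+\sum_j|\nabla\beta(x_j)|^2+\sum_{I\ \mathrm{cut}}\|w_I\|}_\psi .
$$
Then
\begin{equation}\label{eq:splita}
\alpha\Av{\sum_{\beta_i=0,\ \beta_j=\pi/2}\frac{q_iq_j}{|x_i-x_j|}}_\psi\le\cE .
\end{equation}
If $\beta_j=0$ for all protons wherever $\psi\neq0$, and $\beta=\pi/2$ on an open set $\cO$, then also
\begin{equation}\label{eq:splitb}
\sum_j\int\one(x_j\in\cO)\Big(|\nabla_j\psi|^2+(\delta_{j,\cO}^{-2}+u_{j,\cO})|\psi|^2\Big)\le C\cE ,
\end{equation}
where $\delta_{j,\cO}$ and $u_{j,\cO}$ are computed using only the nucleons in $\cO$.
\end{lemma}

\begin{proof}
We use \eqref{eq:IMS} with the angles $\beta_j$. In $\av{H}_{F_S\psi}$, the energies of the groups $S$ and $S^c$ add up to at least $E(Z,N)\|F_S\psi\|^2$, by \eqref{eq:sub}. Wherever $F_S\ne0$, a set $I$ meeting both groups is cut, and a pair as in \eqref{eq:splita} has one member in each group. This proves \eqref{eq:splita}.

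In the second case $S$ consists of neutrons and contains all nucleons in $\cO$. We bound the energy of $S^c$ from below by $E(Z,N)$, and that of $S$ by \eqref{eq:stab} and \eqref{eq:LY}. Since $\sum_S|\nabla_j(F_S\psi)|^2\ge|\nabla_j\psi|^2$ pointwise, we obtain \eqref{eq:splitb}.
\end{proof}

\begin{lemma}\label{lem:ext}
Let $\psi$ be normalized, $e=\av{H}_\psi-E(Z,N)$ and $Z_*=Z+a_Z$. Let $D$ be the diameter of the set of protons. Then $G_\psi(0)+\av{U+\alpha V}_\psi\le C(e+Z_*)$, and for $r\ge1$
\begin{equation}\label{eq:ext}
G_\psi(r)+\alpha\Av{\frac{\one(D>CZr)}{D}}_\psi\le C\big(e+Z_*r^{-2}\big).
\end{equation}
The constant $C$ does not depend on $Z$, $N$ or $\alpha$.
\end{lemma}

\begin{proof}
The first bound follows from \eqref{eq:stab}, \eqref{eq:LY} and $E(Z,N)\le0$. For \eqref{eq:ext} we first locate the protons, using the angles
\begin{equation}\label{eq:meas}
\beta_{z,r}=\frac\pi2-\Theta\Big(\frac{\dist(z,\text{protons})}{r}\Big),\qquad z\in r\mathbb{Z}^3 .
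\end{equation}
At most $CZ$ of them are nonzero. Moreover, $\osc_I\beta_{z,r}\le Cd_I/r$, and this oscillation vanishes unless $z$ is within $2r$ of a member of $I$. Hence the error in \eqref{eq:IMS} is at most $Cr^{-2}\av{Z+U}_\psi$, and the states $\psi_\Lambda=F_\Lambda\psi$, $\Lambda\subset r\mathbb{Z}^3$, satisfy
\begin{equation}\label{eq:meas2}
\sum_\Lambda\av{H-E(Z,N)}_{\psi_\Lambda}\le C(e+Z_*r^{-2}).
\end{equation}
Wherever $\psi_\Lambda\ne0$, every proton is within $r$ of $\Lambda$, and every point of $\Lambda$ is within $2r$ of a proton.

We apply \eqref{eq:splitb} to $\psi_\Lambda$ with
$$
b=\dist(\cdot,\Lambda),\qquad\beta=\Theta\Big(1+\frac{b-s}{\tau r}\Big),\qquad\cO=\{b>4r\},
$$
where $0<\tau\le1$, and we average over $s\in[2r,3r]$. If $\nabla\beta(x_j)\neq0$, then $r\le r_j\le6r$. A cut set $I$ has a member with $r_j\ge r$, and it is cut only for a set of $s$ of measure at most $\tau r+d_I$. All nucleons with $r_j>6r$ lie in $\cO$. So if $r_j\ge16r$, then $\delta_j^{-2}\le\delta_{j,\cO}^{-2}+4r_j^{-2}$, and the sum of $u_j-u_{j,\cO}$ over these $j$ is at most $CUr^{-2}$. Summing over $\Lambda$, we get
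$$
G_\psi(16r)\le C(e+Z_*r^{-2})+C(\tau+r^{-1})G_\psi(r)+C\tau^{-2}\Av{\sum_{r_j\ge r}r_j^{-2}}_\psi .
$$
We choose first $\tau$ and then $\theta$ in \eqref{eq:excl} small. For all $r$ above some constant this gives
$$
G_\psi(32r)\le2^{-11}G_\psi(r)+C(e+Z_*r^{-2}).
$$
Since $32^2=2^{10}$, iteration yields the bound on $G_\psi(r)$.

For the second term in \eqref{eq:ext}, join two points of $\Lambda$ if their distance is at most $10r$, and let $\Lambda'$ be a connected component. We apply \eqref{eq:splita} to $\psi_\Lambda$ with $\beta=\Theta(\dist(\cdot,\Lambda')/r-1)$. If $\nabla\beta(x_j)\ne0$, then $r\le r_j\le5r$. A cut set either has a member with $r_j\ge r$ or has $d_I\ge6r$. By \eqref{eq:meas2} and the bound on $G_\psi(r)$, the quantities $\cE$ therefore add up to at most $C(e+Z_*r^{-2})$. On the other hand, $|\Lambda|\le CZ$. So if $D>CZr$ with $C$ large, then $\Lambda'\ne\Lambda$, and the sum in \eqref{eq:splita} is at least $1/D$.
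\end{proof}

Let $J$ be the third component of the total angular momentum, including spin, and let $d$ be the diameter of the set of all nucleons.

\begin{lemma}\label{lem:J}
Let $Z\ge0$ and $R\ge1$. If a state $\psi$ of $A$ nucleons vanishes for $d>R$, then
$$
\|J\psi\|^2\le C_A\Big(R^2\av{H-E(Z,N)}_\psi+\|\psi\|^2\Big).
$$
\end{lemma}

\begin{proof}
We use induction on $A$, the case $A=1$ being trivial. Take a partition $\sum_{k\ge0}\chi_k(d)^2=1$, with $\chi_0$ supported in $[0,2]$ and $\chi_k$ in $[2^{k-1},2^{k+1}]$, such that $\chi_k$ and $(1-\chi_k^2)^{1/2}$ have derivatives of order $2^{-k}$. The IMS formula for these two functions gives
$$
\av{H-E(Z,N)}_{\chi_k\psi}\le\av{H-E(Z,N)}_\psi+C4^{-k}\|\one(d\in\operatorname{supp}\chi_k)\psi\|^2 .
$$
Since $\|J\psi\|^2=\sum_k\|J\chi_k\psi\|^2$, it suffices to prove the lemma for $\chi_k\psi$ with $R=2^{k+1}$. For $k=0$ it follows from $J^2\le C_A(T+1)$ on $\{d\le2\}$.

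For $k\ge1$, every configuration splits into two clusters at distance at least $R/(4A)$. Hence there is a partition $\sum_Sf_S^2=1$, indexed by the nonempty proper subsets $S$, such that $|\nabla f_S|\le C_A/R$ and the clusters $S$ and $S^c$ are at distance at least $R/(8A)$ where $f_S\ne0$. We may take $f_S$ invariant under rotations, translations and permutations within the clusters. Write $\psi_S=f_S\chi_k\psi$. Let $K_S$ and $K_{S^c}$ be the internal Hamiltonians of the clusters minus their ground state energies, and let $T_{\rm rel}$ be the kinetic energy of the relative motion. By \eqref{eq:decay} and \eqref{eq:sub},
$$
\sum_S\av{K_S+K_{S^c}+T_{\rm rel}}_{\psi_S}\le\av{H-E(Z,N)+C_AR^{-2}}_{\chi_k\psi}.
$$
Now $J=J_S+J_{S^c}+J_{\rm rel}$. The first two terms are controlled by the induction hypothesis, and $\|J_{\rm rel}\psi_S\|^2\le C_AR^2\av{T_{\rm rel}}_{\psi_S}$.
\end{proof}

We can now state the Hardy inequality. For $v\in\R^3$, consider the projection in $L^2(\R^3;\mathbb{C}^2)$ onto the functions that have spin down and are radial about $v$. A neutron in the kernel of this projection is called \emph{active}. The projection commutes with $|x-v|$, so there is a self-adjoint operator
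$$
y_v=\max\{|x_j-v|:\ j\text{ is an active neutron}\},\qquad\max\emptyset=0 .
$$
It acts on the $L^2$ space without the hard core constraint, and it commutes with the positions of the protons. We may therefore define the translation invariant operator $y=y_X$, where $X$ is the center of mass of the protons. We put
$$
Q=\frac N2+J,\qquad M=2e^{2\pi}.
$$

\begin{proposition}
For every $Z\ge1$ there are $L$ and $Q_0$ with the following property. Let $N\le N_*$ and $r\in\{1,M,M^2,\dots\}$. Let $\varphi$ be a state of $Z$ protons and $N$ neutrons which vanishes for $d>Lr$ and is an eigenfunction of $Q$ with eigenvalue greater than $Q_0$. Then
\begin{equation}\label{eq:hardy}
\av{H-E(Z,N_*)}_\varphi\ge\frac18\Av{\frac1{\max(y,r)^2}-\frac1{(Mr)^2}}_\varphi .
\end{equation}
\end{proposition}

\begin{proof}[Proof of the theorem]
Suppose that there is a ground state with $N>2Q_0$. By rotation invariance, there is a normalized ground state $\psi$ which is an eigenfunction of $J$ with a nonnegative eigenvalue. We apply \eqref{eq:hardy}, with $N_*=N$, to $\varphi=\cos\Theta(2d/(Lr))\,\psi$. By \eqref{eq:IMS}, the left side is at most $Cr^{-2}\|\one(d\ge Lr/2)\psi\|^2=o(r^{-2})$ as $r\to\infty$. Since $\varphi\to\psi$, the right side is $\frac18(1-M^{-2}+o(1))r^{-2}$. This is a contradiction.
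\end{proof}

\begin{proof}[Proof of the proposition]
Constants may now depend on $Z$ and $\alpha$. We use parameters $\theta>0$, $0<\varepsilon<1/(3M)$ and $L\ge2M$, which are chosen in Step~6. Constants denoted by $C$ do not depend on them. We write $B(s)$ for the ball of radius $s$ about the origin.

Suppose that no $Q_0$ works. For each $Q_0\in\mathbb{N}$ take an $N_*$ for which the assertion fails, the smallest $r$ for which it fails, and a normalized $\varphi$ violating \eqref{eq:hardy}. The symbols $o$ and $O$ refer to the limit $Q_0\to\infty$, with $\theta,\varepsilon,L$ fixed.

The operator $K=H-E(Z,N_*)$ is nonnegative for every neutron number up to $N_*$, whether or not the center of mass is removed. We have $\av{K}_\varphi\le r^{-2}$, so Lemma~\ref{lem:ext} gives
\begin{equation}\label{eq:G}
G_\varphi(0)+\av U_\varphi\le C,\qquad G_\varphi(s)\le C(s^{-2}+r^{-2})\quad\text{for } s\ge1.
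\end{equation}
If $A$ were bounded along a subsequence, then so would be $Q$, by Lemma~\ref{lem:J}. Hence $A\to\infty$. Since $N\le(Lr)^2G_\varphi(0)$, we have $A=O(r^2)$ and $r\to\infty$. By the minimality of $r$, \emph{the assertion holds at the scale $\rho:=r/M$.}

\step{Step 1: Fixing the protons near the origin.}
Let $g$ be the normalized Gaussian proportional to $e^{-|x|^2/(2\sigma^2)}$, where $\sigma=rA^{-1/3}$. Let $\Psi_0=g\otimes\varphi$ be the normalized function on $\R^{3A}$ whose center of mass is in the state $g$. The additional kinetic energy is $C/(A\sigma^2)=o(r^{-2})$.

Let $p$ be the largest distance of a proton from the origin. We claim that $p/r\to0$ in probability. By \eqref{eq:ext} at the scale $r^{3/4}$ and $D\le Lr$, the event $D>Cr^{3/4}$ has probability $O(r^{-1/2})$. For fixed $\eta>0$, the expected number of nucleons with $r_j\ge\eta r$ is at most $(Lr)^2G_\varphi(\eta r)=O(1)$. Since $A\to\infty$, it follows that $A^{-1}\sum_jr_j=o(r)$ in probability. Every proton is within $D+A^{-1}\sum_jr_j$ of the center of mass, and $\sigma=o(r)$. This proves the claim.

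For the single angle $\Theta(p/(\eta r))$, the error in \eqref{eq:IMS} is at most
$$
C(\eta r)^{-2}\av{(1+U)\one(p\ge\eta r/2)}_{\Psi_0}+C(\eta r)^{-3}\av U_{\Psi_0}.
$$
This is $O(r^{-2})$ for every fixed $\eta$. Hence both the norm and the $K$-energy of $\sin\Theta(4p/(\eta r))\Psi_0$ tend to zero, and by \eqref{eq:stab} so does the expectation of $U$ in this function. Thus the error is in fact $o(r^{-2})$. This remains true if $\eta\to0$ slowly enough. With such an $\eta$ we put $\Psi_1=\cos\Theta(p/(\eta r))\Psi_0$. Then $\|\Psi_1-\Psi_0\|\to0$, and in $\Psi_1$ all protons are within $o(r)$ of the origin.

For a function $\Phi$, and by linearity for a mixed state, we define
$$
\cT(\Phi)=\sum_j\int\one(|x_j|>\varepsilon r/2)\big(r^2|\nabla_j\Phi|^2+|\Phi|^2\big).
$$
By \eqref{eq:G} with $s=\varepsilon r/4$,
\begin{equation}\label{eq:T}
\cT(\Psi_1)+r^2\Av{\sum_{|x_j|>\varepsilon r/2}\delta_j^{-2}}_{\Psi_1}=O(1).
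\end{equation}

\step{Step 2: Switching off the outer interactions.}
Let
$$
\beta(t)=\frac\pi2-\Theta\Big(\frac{3\log t}{\log r}\Big),\qquad D_j^s=\max(\delta_j,\,s-|x_j|).
$$
Thus $\beta(t)=\pi/2$ for $t\le r^{1/3}$, $\beta(t)=0$ for $t\ge r^{2/3}$, and $|\beta'(t)|\le C/(t\log r)$. We put $\Psi=\cos\beta(\min_jD_j^{\varepsilon r})\,\Psi_1$. By \eqref{eq:T}, the IMS error is $O(r^{-2}(\log r)^{-2})$ and $\|\Psi-\Psi_1\|^2=O(r^{-2/3})$. In $\Psi$, a nucleon outside $B(\varepsilon r)$ has no neighbor within distance $r^{1/3}$.

Let $K'$ be the quadratic form, without hard core constraint, obtained from $K$ by multiplying each $w_I$ by $\prod_{j\in I}\one(|x_j|\le\varepsilon r)$. On the configurations just described, the potentials in $K$ and $K'$ differ by at most
\begin{equation}\label{eq:KK}
CA^me^{-\mu r^{1/3}}=o(r^{-2}).
\end{equation}
The pieces that we have cut away have nonnegative $K$-energy. Therefore
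\begin{equation}\label{eq:Psi}
\av{K'}_\Psi\le\av K_\varphi+o(r^{-2}),\qquad\|\Psi-g\otimes\varphi\|\to0,\qquad\cT(\Psi)=O(1).
\end{equation}
All cutoffs were rotation invariant. So $\Psi$ has the same value of $Q$ as $\varphi$, where $J$ is now taken about the origin.

\step{Step 3: Removing outer neutrons.}
We perform four operations. They preserve all $|x_j|$ and act only on the nucleons outside $B(2\varepsilon r)$. These are neutrons, and they are free particles for $K'$. To \emph{discard} some of them means to take the partial trace over their variables. This produces a mixed state, not normalized, with fewer neutrons, and it lowers the $K'$-energy by their kinetic energy. Let
$$
h=\max(y_0,\rho)^{-2}.
$$

(a) Let $P$ be the one-body projection onto the orthogonal complement of the radial functions. Define $\gamma(t)$ by $\tan(\gamma/2)=(t/\rho)^{5/4}$ for $3\varepsilon r\le t\le\rho$, so that $\gamma'=\frac54t^{-1}\sin\gamma$ there. Put $\gamma=\pi/2$ for $t\ge\rho$ and $\gamma=0$ for $t\le2\varepsilon r$. On $[2\varepsilon r,3\varepsilon r]$ interpolate linearly, so that $\gamma'^2\le C\varepsilon^{1/2}r^{-2}$ there. With $\mathsf s=\sin\gamma(|x|)P$ and $\mathsf c=(1-\mathsf s^2)^{1/2}$, we split $\Psi$ into the pieces
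$$
\Psi_S=\prod_{j\in S}\mathsf s_j\prod_{j\notin S}\mathsf c_j\,\Psi ,
$$
and in $\Psi_S$ we discard the neutrons in $S$. For a one-body function $u$,
$$
\|\nabla\mathsf su\|^2+\|\nabla\mathsf cu\|^2=\|\nabla u\|^2+\|\gamma'Pu\|^2,\qquad\|\nabla\mathsf su\|^2\ge\tfrac94\big\||x|^{-1}\mathsf su\big\|^2 .
$$
The second bound is Hardy's inequality on the range of $P$. We have $\frac94-\frac{25}{16}>\frac14$. By \eqref{eq:G}, the expected number of neutrons with $2\varepsilon r\le|x_j|\le3\varepsilon r$ is at most $C$. Moreover, the discarded neutrons are active, so they satisfy $|x_j|\le y_0$. Hence the total energy decreases by at least
$$
\frac14\sum_{S\ne\emptyset}\av h_{\Psi_S}-C\varepsilon^{1/2}r^{-2}.
$$

(b) The function $\Psi_\emptyset$ is radial in each variable $x_j$ in the region $|x_j|>\rho$. On such functions, $\max(y_0,\rho)$ is multiplication by
$$
Y=\max\big(\{\rho\}\cup\{|x_j|:\ j\text{ has spin up}\}\big).
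$$
We multiply $\Psi_\emptyset$ by the cosine and the sine of the angle $\Theta(1+(2\pi)^{-1}\log(Y/\rho))$, and call the results $\Phi_1$ and $\Phi_2$. Then $Y\le r/2$ in $\Phi_1$ and $Y>\rho$ in $\Phi_2$. The gradient of the angle is at most $1/(4Y)$, so the energy increases by at most $\frac1{16}\av h_{\Psi_\emptyset}\le\frac1{16}\av h_\Psi$.

(c) Let $\Phi_{2,j}$ be the restriction of $\Phi_2$ to the set where $j$ is the outermost neutron with spin up. If $j$ and $k$ both have spin up and lie outside $B(\rho)$, then $\Phi_2$ is an antisymmetric function of $|x_j|$ and $|x_k|$. Its trace on $\{|x_j|=|x_k|\}$ thus vanishes. Its trace on $\{Y=\rho\}$ vanishes as well. Consequently $\Phi_{2,j}\in H^1$, and splitting $\Phi_2$ into the $\Phi_{2,j}$ costs no energy. In $\Phi_{2,j}$ we discard neutron $j$. By Hardy's inequality in $x_j$, the energy decreases in total by at least $\frac14\av h_{\Phi_2}$.

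(d) We split $\Phi_1$ using the angles $\Theta(4|x_j|/(L\rho))$, and in $F_S\Phi_1$ we discard the neutrons in $S$. By \eqref{eq:excl} and \eqref{eq:G}, the energy increases by at most
$$
C\Av{\sum_{r_j\ge L\rho/5}r_j^{-2}}_\varphi\le\big(C\theta+C_\theta L^{-2}\big)r^{-2}.
$$
Since $L\rho/4\ge r/2$, the neutrons discarded here are radial and have spin down. Discarding one of them lowers $N/2$ by $1/2$ and raises $J$ by $1/2$. Thus neither $Q$ nor $y_0$ changes.

Let $\Gamma_1$ be the sum of the mixed states obtained in (d). It has the same value of $Q$ as $\varphi$, it is supported where $d\le L\rho$ and $y_0\le r/2$, and $\tr h\Gamma_1=\av h_{\Phi_1}$. Let $\Gamma_2$ be the sum of the mixed states obtained in (c) and, for $S\ne\emptyset$, in (a). Put $\Gamma=\Gamma_1+\Gamma_2$. The splittings in (a) and (b) commute with $y_0$, so we have shown that
\begin{equation}\label{eq:gain}
\tr K'\Gamma\le\av{K'}_\Psi-\tfrac14\big(\av h_\Psi-\av h_{\Phi_1}\big)+\tfrac1{16}\av h_\Psi+\omega r^{-2},
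\end{equation}
where $\omega=C(\varepsilon^{1/2}+\theta)+C_\theta L^{-2}$. By construction,
\begin{equation}\label{eq:same}
\Gamma\text{ and }\Psi\text{ agree on all observables of the nucleons in }B(2\varepsilon r).
\end{equation}
This applies to the potential terms of $K'$ and to the kinetic energy in $B(\varepsilon r/2)$. Since no particles have been added, \eqref{eq:Psi} and \eqref{eq:gain} give $\cT(\Gamma)=O(1)$.

\step{Step 4: Restoring the interactions.}
We split $\Gamma_i$, $i=1,2$, using the angles $\beta(D_j^{2\varepsilon r})$, and in the piece labelled by $S$ we discard the nucleons in $S$. If $D_j^{2\varepsilon r}<r^{2/3}$, then $x_j$ and its nearest neighbor lie outside $B(\varepsilon r)$. We have
$$
\tr\Big(\sum_j\one\big(D_j^{2\varepsilon r}<r^{2/3}\big)\,\delta_j^{-2}\,\Gamma\Big)=O(r^{-2}).
$$
To see this, split $\Gamma$ with the angles $\Theta(2|x_j|/(\varepsilon r))$, apply \eqref{eq:LY} to the outer group and use $\cT(\Gamma)=O(1)$. As in Step~2, it follows that the IMS error is $o(r^{-2})$. It also follows that the piece $\widetilde\Gamma_i$ with $S=\emptyset$ satisfies $\|\widetilde\Gamma_i-\Gamma_i\|_1\to0$.

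In every piece, a remaining nucleon outside $B(\varepsilon r)$ has no neighbor within distance $r^{1/3}$. For pairs in $B(2\varepsilon r)$ this follows from Step~2 and \eqref{eq:same}. For all other pairs it follows from the present cutoff. Together with \eqref{eq:same}, this shows that every piece satisfies the hard core condition, and \eqref{eq:KK} applies to it. Using $K\ge0$, we conclude that
\begin{equation}\label{eq:restore}
\tr K'\Gamma_1\ge\tr K\widetilde\Gamma_1-o(r^{-2}),\qquad\tr K'\Gamma_2\ge-o(r^{-2}).
\end{equation}

\step{Step 5: Removing the center of mass again.}
Let $\chi$ be a smooth function which vanishes on $B(\varepsilon r/2)$, equals $1$ outside $B(\varepsilon r)$, and satisfies $0\le\chi\le1$ and $|\nabla\chi|\le C/(\varepsilon r)$. For $v\in\R^3$ let $\cU_v$ be the unitary operator that moves all nucleons by the time one flow of the vector field $\chi v$. It commutes with the number $n$ of nucleons outside $B(\varepsilon r/2)$. We estimate its generator on $\{n\le k\}$ by the Schwarz inequality, and we use Markov's inequality on $\{n>k\}$. This gives, for every $k$,
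$$
\|(\cU_v-1)\Phi\|^2\le\big(C_\varepsilon k|v|^2r^{-2}+4k^{-1}\big)\cT(\Phi).
$$
So if $|v|=o(r)$, then $\cU_v$ acts on $\Psi$, $\Gamma$ and $\Gamma_1$ as the identity, up to $o(1)$. The protons are not moved, so $v$ may depend on their positions. We draw two conclusions.

First, $\cU_X$ translates all nucleons outside $B(2\varepsilon r)$ by $X$. Therefore $\cU_X\max(y_0,\rho)\,\cU_X^*=\max(y,\rho)$. It follows that in $\Psi$ and in $\Gamma_1$, for $s\in\{\rho,r\}$,
\begin{equation}\label{eq:yy}
\text{the expectation of }\ \max(y,s)^{-2}-\max(y_0,s)^{-2}\ \text{ is }o(r^{-2}).
\end{equation}

Second, we claim that the center of mass of $\Gamma$ is asymptotically in the state $g$. Let $\tau_v$ be the translation of all nucleons by $v=\sigma\xi$, with $\xi\in\R^3$ fixed. The operator $\tau_v\cU_v^*$ acts only in $B(2\varepsilon r)$. Hence \eqref{eq:same} and \eqref{eq:Psi} give
$$
\tr\tau_v\Gamma=\av{\tau_v}_\Psi+o(1)=\langle g,\tau_vg\rangle+o(1).
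$$
Thus, with $\sigma$ as the unit of length, the distribution of the total momentum in $\Gamma$ converges to that in $g$. The same holds for the position of the center of mass. Indeed, in both $\Gamma$ and $\Psi$ all nucleons lie in $B((L+1)r)$, and $n=O(1)$ in probability. So the center of mass differs from that of the nucleons in $B(2\varepsilon r)$ by $O(r/A)=o(\sigma)$ in probability, and we can use \eqref{eq:same}.

The rescaled reduced density matrices of the center of mass thus have tight position and momentum distributions. Hence they are precompact in trace norm. Every limit has the same harmonic oscillator energy as the Gaussian ground state, so it is the projection onto that state. This proves the claim.

Since $0\le\Gamma_1\le\Gamma$, projecting the center of mass of $\widetilde\Gamma_1$ onto $g$ changes $\widetilde\Gamma_1$ by $o(1)$ in trace norm. The result has the form $|g\rangle\langle g|\otimes\Gamma'$, where $\Gamma'$ is a mixture of translation invariant states. The projection commutes with the nonnegative internal part of $K$, so $\tr K\Gamma'\le\tr K\widetilde\Gamma_1$. The states in $\Gamma'$ vanish for $d>L\rho$. Since $g$ is radial, they have the same value of $Q$ as $\varphi$. We may therefore apply \eqref{eq:hardy} to them at the scale $\rho$. With \eqref{eq:yy} we obtain
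\begin{equation}\label{eq:ind}
\tr K\widetilde\Gamma_1\ge\tfrac18\av{h-r^{-2}}_{\Phi_1}-o(r^{-2})\ge\tfrac3{32}\av h_{\Phi_1}-o(r^{-2}),
\end{equation}
because $h\ge4r^{-2}$ in $\Phi_1$.

\step{Step 6: Conclusion.}
Combining \eqref{eq:Psi}, \eqref{eq:gain}, \eqref{eq:restore} and \eqref{eq:ind}, we find
$$
\av K_\varphi\ge\tfrac3{16}\Big(\sum_{S\ne\emptyset}\av h_{\Psi_S}+\av h_{\Phi_2}\Big)+\tfrac1{32}\av h_{\Phi_1}-(\omega+o(1))r^{-2}.
$$
We always have $h\ge\max(y_0,r)^{-2}$, and in $\Phi_1$ we have $h\ge4\max(y_0,r)^{-2}$. By \eqref{eq:yy} and \eqref{eq:Psi},
$$
\av K_\varphi\ge\tfrac18\av{\max(y,r)^{-2}}_\varphi-(\omega+o(1))r^{-2}.
$$
We choose $\varepsilon$ and $\theta$ small, and then $L$ large, so that $\omega<1/(8M^2)$. For large $Q_0$ this contradicts the assumption that $\varphi$ violates \eqref{eq:hardy}.
\end{proof}

\begin{proof}[Proof of the corollary]
In view of the theorem, it remains to bound $Z$. Let $\psi$ be a normalized ground state. Constants are now independent of $Z$, $N$ and $\alpha$. Put $\varrho(x)=1+\dist(x,\text{protons})$ and $\varrho_j=\varrho(x_j)$. Summing the bounds of Lemma~\ref{lem:ext} over dyadic scales, with $e=0$ and $Z_*\le CZ$, gives
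\begin{equation}\label{eq:moment}
\Av{U+\alpha V+\sum_j\big(\varrho_j^{-1}+\varrho_ju_j\big)}_\psi\le CZ .
\end{equation}

Following \cite{FKN}, we cut along the plane $\nu\cdot x=\ell$, where $\nu\in\mathbb{S}^2$ and $\ell\in\R$. Our cut will widen with the distance from the protons. Fix a power of two $R_*\ge A$. We first split $\psi$ into states $\psi_\Lambda$, using the angles $\beta_{z,R}$ from \eqref{eq:meas} for all $R\in\{1,2,4,\dots,R_*\}$ and all $z\in R\mathbb{Z}^3$ with $|\nu\cdot z-\ell|\le2R$. Each pair $(z,R)$ is used for a set of $\ell$ of measure $4R$. So the IMS error, integrated over $\ell$, is at most $C\sum_RR^{-1}\av{Z+U}_\psi\le CZ$.

Given $\Lambda$, we define
$$
\lambda(x)=\min\Big(R_*,\min_{(z,R)\in\Lambda}\big(R+|x-z|\big)\Big),\qquad
\beta(x)=\Theta\Big(\frac32+\frac{7(\nu\cdot x-\ell)}{\lambda(x)}\Big).
$$
Wherever $\psi_\Lambda\ne0$ we have $\lambda\ge\min(R_*,\varrho/3)$, and on the plane we also have $\lambda\le6\varrho$. For the latter, take a dyadic $R\in[\varrho(x),2\varrho(x))$. If $R\le R_*$, use the point of $R\mathbb{Z}^3$ closest to the proton nearest to $x$. Otherwise use $\lambda\le R_*$.

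Since $\lambda$ and $\varrho$ are $1$-Lipschitz, the transition region $|\nu\cdot x-\ell|\le\lambda(x)/14$ is contained in $|\nu\cdot x-\ell|\le\min(R_*,\varrho(x))$. There, $|\nabla\beta|\le C/\min(R_*,\varrho)$. Moreover, a cut set $I$ has a member with $|\nu\cdot x_j-\ell|\le\varrho_j+d_I$.

We apply \eqref{eq:splita} to $\psi_\Lambda$, sum over $\Lambda$ and integrate over $\ell$. Since $\varrho_j=1$ for protons, \eqref{eq:moment} gives
$$
\alpha\Av{\sum_{i<j}q_iq_j\frac{|\nu\cdot(x_i-x_j)|-2}{|x_i-x_j|}}_\psi\le CZ+C\Av{\sum_j\big(\varrho_j^{-1}+R_*^{-1}+\varrho_ju_j\big)}_\psi\le CZ .
$$
The average of $|\nu\cdot x|$ over $\nu\in\mathbb{S}^2$ is $|x|/2$. Hence $\alpha Z(Z-1)/4\le CZ+2\alpha\av V_\psi\le CZ$, that is, $Z\le1+C/\alpha$. For each of these finitely many $Z$, the theorem leaves only finitely many $N$.
\end{proof}

\end{document}
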